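\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,url}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\height}{\mathrm{ht}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title[Rationality is generic]{Rationality is generic for Thurston maps of high degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

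\begin{abstract}
Fix $n\ge 4$. Up to twisting by mapping classes, there are finitely many
Thurston maps of degree $d$ with $n$ marked points. We prove that, once
the twisting is normalized, all but a fraction $O(d^{-1/4+\eta})$ of them
are equivalent to rational maps, and remain so under every twist of word
length at most $c\log d$. We also find the asymptotic number of rational
maps of degree $d$ with $n$ labelled postcritical points. Both results
come from showing that the pullback map of a typical branched cover is
nearly constant on a large part of Teichm\"uller space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $P$ be a set of $n\ge 4$ points in the Riemann sphere $S^2$. In this
paper a \emph{Thurston map} is an orientation-preserving branched covering
$F\colon S^2\to S^2$ of degree $d\ge 2$ such that $P$ contains $F(P)$ and
all critical values of $F$. Pulling back complex structures gives a
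holomorphic self-map $\sigma_F$ of the Teichm\"uller space $\cT$ of
$(S^2,P)$. If $\sigma_F$ has a fixed point, then $F$ is equivalent to a
rational map. Apart from Euclidean exceptions, W.~Thurston's theorem says
that a fixed point exists exactly when no multicurve obstructs it \cite{DH}.

Whether a given map is obstructed can be decided \cite{BBY}. For nearly
Euclidean Thurston maps, Floyd, Parry and Pilgrim \cite{FPP} bound the
size of this computation. Their bound involves the derivative of
$\sigma_F$ on the thick part of $\cT$, for which they have no explicit
estimate. Such results treat one map at a time, and leave open how common
obstructions are. For mapping classes the corresponding question has a
well-known answer: a random one is pseudo-Anosov \cite{Ma}. On the side of
rational maps, postcritically finite parameters have been counted when the
degree is fixed and the critical orbits are long \cite{KR,GOV}. Here we fix
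$n$ and let the degree grow. We show that obstructions become rare, and we
count the rational maps.

There are infinitely many Thurston maps of each degree, so we must say what
is being counted. A \emph{marked cover} is a branched covering
$g\colon S\to S^2$ by a sphere, with critical values in $P$, together with
an injection $P\to g^{-1}(P)$. We take marked covers up to homeomorphism
of $S$. A Thurston map $F$ \emph{represents} a marked cover, and the other
representatives are its twists $F\circ h$, where $h$ lies in the pure
mapping class group $G$ of $(S^2,P)$. By a formula of Bousquet-M\'elou and
Schaeffer \cite{BMS}, the number $D=D_n(d)$ of marked covers of degree $d$
satisfies
\[
D_n(d)\sim \frac{n\,(n-2)^{n-5/2}}{\sqrt{2\pi(n-1)}}\;d^{\,n-7/2}\,\kappa_n^d,
\qquad \kappa_n=\frac{(n-1)^n}{(n-2)^{n-2}}.
\]
Probabilities and expectations refer to the uniform distribution on this
finite set.

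Twisting can create and destroy obstructions \cite{BN}, so we normalize
it. Let $\tau_0\in\cT$ be the standard complex structure. Fix a
\emph{Siegel set} $\cS\subset\cT$. This is a coarse fundamental domain for
$G$ in which the twisting about short curves is bounded; the definition is
in Section~\ref{sec:notation}. When $n=4$, it may be any suitable
enlargement of the usual ideal quadrilateral for $\overline\Gamma(2)$. We
call $F$ \emph{reduced} if $\sigma_F(\tau_0)\in\cS$. Every marked cover
has a reduced representative. Fix also a finite generating set of $G$.

\begin{thm}[Rationality is generic]\label{thm:main}
For every $n\ge 4$ and $\eta>0$ there is $c>0$ such that all but a fraction
$O(d^{-1/4+\eta})$ of the marked covers of degree $d$ have the following
property. If $F$ is a reduced representative and $h\in G$ has word length
at most $c\log d$, then $F\circ h$ is equivalent to a rational map.
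\end{thm}

With four marked points, the setting of \cite{FPP}, the statement can be
made without Siegel sets.

\begin{thm}[Four marked points]\label{thm:four}
Let $n=4$ and $0<\eta<1/8$. All but a fraction $O(d^{-\eta/2})$ of the
marked covers of degree $d$ have the following properties.
\begin{enumerate}
\item Some representative is $d^{1/4+\eta}$-quasiregular.
\item Every $d^{1/2-\eta}$-quasiregular representative is equivalent to a
rational map.
\end{enumerate}
\end{thm}

Let $\cR_n(d)$ be the set of M\"obius conjugacy classes of rational maps of
degree $d$ with exactly $n$ postcritical points, labelled by $P$. We omit
the flexible Latt\`es maps. Our third result says that there is
asymptotically one rational map per marked cover.

\begin{thm}[Counting rational maps]\label{thm:count}
For every $n\ge 4$,
\[ \#\cR_n(d)=\bigl(1+O(d^{-1/13})\bigr)\,D_n(d). \]
For all but a fraction $O(d^{-1/13})$ of these maps, every eigenvalue of the
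pullback map at its fixed point has modulus at most $d^{-1/12}$.
\end{thm}

For example, $\#\cR_4(d)\sim 8\sqrt{d/(3\pi)}\,(81/4)^d$. We make some
remarks on these statements.

\begin{enumerate}
\item The normalization loses few rational maps. The proof of
Theorem~\ref{thm:count} shows that almost every element of $\cR_n(d)$ is
equivalent to a map $F$ for which $\sigma_F(\tau_0)$ is within a bounded
distance of $\cS$.
\item The theorems concern averages over all covers. They say nothing about
sparse subfamilies such as the nearly Euclidean maps, and they do not bound
the worst-case constant of \cite{FPP}. We do not claim that the exponents
are optimal.
\item Special covers with constant or strongly contracting pullback maps are
constructed in \cite{BEKP,DKM}. Theorem~\ref{thm:derivative} below shows
that strong contraction is the rule.
\item When $n=4$, a cover is a sphere tiled by $2d$ rectangles.
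Theorem~\ref{thm:derivative} implies that changing the shape of the
rectangles hardly changes the cross-ratio of four random vertices. For some
other random planar maps, the uniformization has recently been shown to
converge to Liouville quantum gravity \cite{HY,OA}. We neither use nor prove
any such convergence.
\end{enumerate}

The proofs rest on two estimates. In Section~\ref{sec:notation} we give
$\cT$ a $G$-invariant metric, with volume $\mu$, and a \emph{height}
$\height(\tau)\ge1$, which measures the size of the logarithms of the
cross-ratios of $\tau$. The quantities $\norm{d\sigma_F}$ and
$\height(\sigma_F(\tau_0))$ depend only on the marked cover. Put
$\cM=\cT/G$ and
\[ \eps_d=d^{-1/2}\log d. \]

\begin{thm}[Typical pullback maps are nearly constant]\label{thm:derivative}
There is $r_0>0$ such that for all $d$ and all $\tau\in\cT$,
\[
\bbE\sup_{B(\tau,4r_0)}\norm{d\sigma_F}^2\lesssim \height(\tau)\,\eps_d .
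\qquad\text{Moreover}\qquad
\int_{\cM}\bbE\norm{d\sigma_F}^2\,d\mu\lesssim\eps_d .
\]
\end{thm}

\begin{thm}[Typical covers have small height]\label{thm:height}
With probability $1-O(1/d)$ we have
$\height(\sigma_F(\tau_0))\lesssim d^{1/4}\log^3d$.
\end{thm}

Thus $\sigma_F$ contracts strongly at heights well below $d^{1/2}$, while
the orbit of $\tau_0$ starts at height at most about $d^{1/4}$. This gap
produces the fixed point.

To prove Theorem~\ref{thm:derivative}, we express the mean square
derivative through the average Thurston multiplier of a curve, and estimate
that average by counting. The first step uses the correspondence on moduli
space \cite{Ko,KPS}, whose degrees and boundary behavior are studied in
\cite{R1,R2}. It resembles the computation of degrees on Teichm\"uller
curves from moduli of cylinders \cite{EKZ}. The second step cuts a cover
along loops, as is done for loop models on random maps \cite{BBG}.
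Theorem~\ref{thm:height} combines Koebe's theorem with an encoding of covers
by labelled trees \cite{BDG,BFG}.\\

\noindent{\bf Organization.} Section~\ref{sec:notation} fixes notation.
Section~\ref{sec:derive} deduces Theorems~\ref{thm:main} and \ref{thm:four}
from the two estimates. Section~\ref{sec:mult} bounds the average
multiplier, and Section~\ref{sec:derivative} uses this to prove
Theorem~\ref{thm:derivative}. Section~\ref{sec:height} proves
Theorem~\ref{thm:height}, and Section~\ref{sec:count} proves
Theorem~\ref{thm:count}.

\section{Notation}\label{sec:notation}

We put $m=n-3$. The constants $C,c>0$, and those implied by $\lesssim$ and
$\asymp$, may depend on $P$, $\cS$, $\eta$ and the generating set, but never
on $d$. We write $(x)_k=x(x-1)\cdots(x-k+1)$.

{\bf Covers.} A \emph{cover} is a marked cover without the injection. Its
\emph{vertices} are the points of $g^{-1}(P)$. By the Riemann--Hurwitz
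formula there are $N=(n-2)d+2$ of them. Let $Z_d$ be the number of covers of
degree $d$, each weighted by $1/|\Aut|$, where $\Aut$ is the deck group. By
\cite{BMS},
\begin{equation}\label{eq:Z}
Z_d=\frac{n(n-1)^{d-1}}{d\,N(N-1)}\binom{(n-1)d}{d}\asymp z_0^{-N}d^{-7/2},
\qquad z_0=\kappa_n^{-1/(n-2)}.
\end{equation}
A nontrivial deck transformation fixes only two points, so $D=(N)_nZ_d$. A
uniform marked cover is therefore a cover chosen with weight $1/|\Aut|$,
together with a uniform injection of $P$ into its vertices.

{\bf The metric and the height.} Let $\Sigma=\bbP^1-\{0,1,\infty\}$. Its
hyperbolic area form $\omega$ has total mass $2\pi$. Each four-point subset
$Q\subset P$, in a chosen order, gives a cross-ratio
$\lambda_Q\colon\cM\to\Sigma$. We give $\cM$ and $\cT$ the complete K\"ahler
metric with form $\varpi=\sum_Q\lambda_Q^*\omega$, and we put
\[ \height=1+\max_Q\bigl(\bigl|\log|\lambda_Q|\bigr|+\bigl|\log|1-\lambda_Q|\bigr|\bigr). \]
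When $n=4$, this is the hyperbolic metric on $\cT=\bbH$. The group $G$ acts
freely and isometrically on $\cT$ by the maps $\sigma_h$, and
$\sigma_{F\circ h}=\sigma_h\circ\sigma_F$.

{\bf The Hurwitz space.} Letting the branch points of all marked covers of
degree $d$ vary gives a smooth quasiprojective variety $\cW$, usually
disconnected, with regular maps $X,Y\colon\cW\to\cM$; see \cite{Ko,R2}. The
map $Y$ records the marked points of the target and is a covering of degree
$D$. The map $X$ records the marked points of the source. The local branches
of $X\circ Y^{-1}$ are the maps induced by the $\sigma_F$, one for each
marked cover. In particular $\bbE\norm{d\sigma_F}^2$ is a function on $\cM$.

{\bf Charts.} Let $\Mbar$ be the space of stable curves. Its boundary is a
normal crossing divisor, and a small loop around a boundary component is a
Dehn twist. Near a point lying on exactly $k$ boundary components, there are
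coordinates $t_1,\dots,t_m$ of the following kind \cite[Appendix D]{MS}. For
$j\le k$, the function $t_j$ is a constant multiple of a cross-ratio, and
its zero set is the $j$-th component. For $j>k$, it is an affine function of
a cross-ratio whose value at the point lies in $\Sigma$. We scale the $t_j$
so that they identify a small neighborhood $U$ with $\bbD^m$. We fix
finitely many such charts for which the sets $\{\max|t_j|<1/2\}$ cover
$\Mbar$.

The universal cover of $U\cap\cM$ is $\Omega=\bbH^k\times\bbD^{m-k}$, with
$t_j=e^{2\pi is_j}$ for $j\le k$ and $t_j=s_j$ for $j>k$. We give $\Omega$
the product hyperbolic metric. A \emph{lifted chart} is a lift
$\Phi\colon\Omega\to\cT$ of the map $\Omega\to\cM$. It is injective, because
twists about $k$ disjoint curves generate a free abelian group of rank $k$.
A \emph{sector} is a set
\[ \Phi\bigl(\{s:\ |t_j|\le1/2\text{ for all }j,\ \ |\mathrm{Re}\,s_j|\le1\text{ for }j\le k\}\bigr). \]
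A \emph{Siegel set} is a finite union of sectors which projects onto $\cM$.
We write $\Pi(s,r)\subset\Omega$ for the product of the hyperbolic discs of
radius $r$ about the $s_j$.

\begin{lemma}\label{lem:charts}
There are $r_0,r_1\in(0,1)$ with the following properties. Let $\Phi$ be a
lifted chart, let $s$ satisfy $\max|t_j|\le1/2$, and let $\tau=\Phi(s)$.
\begin{enumerate}
\item $|d\Phi(v)|\lesssim|v|$ on $\Omega$, and $|d\Phi(v)|\asymp|v|$ on
$\Pi(s,2r_1)$.
\item $B(\tau,4r_0)\subset\Phi(\Pi(s,r_1))$.
\item $\height\circ\Phi\asymp1+\sum_{j\le k}\mathrm{Im}\,s_j$ on $\Pi(s,2r_1)$.
\end{enumerate}
Consequently $\height\asymp\height(\tau)$ on $B(\tau,4r_0)$, and
$\mu(B(\tau,r))\asymp r^{2m}$ for $r\le4r_0$. Also
$\norm{d\sigma_F}\lesssim1$ everywhere, for every $F$.
\end{lemma}

\begin{proof}
Choose $r_1$ so that $\max|t_j|\le3/4$ on $\Pi(s,2r_1)$. Apply the Schwarz
lemma to the maps $\lambda_Q\circ\Phi\colon\Omega\to\Sigma$ to get the upper
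bound in (1). For the lower bound, keep only the $m$ cross-ratios used as
coordinates. Where $|t_j|\le3/4$, the metric which the $j$-th one pulls back
from $\Sigma$ is comparable to that of the $j$-th factor of $\Omega$.
Statement (2) follows from (1) by lifting paths. Statement (3) holds because
every cross-ratio is a unit times a Laurent monomial in $t_1,\dots,t_k$. The
claims on height and volume follow. The last claim follows from (1) and the
Schwarz lemma for $\lambda_Q\circ\sigma_F\circ\Phi$.
\end{proof}

\section{Deriving generic rationality}\label{sec:derive}

In this section we assume Theorems~\ref{thm:derivative} and
\ref{thm:height}.

\begin{lemma}\label{lem:banach}
Let $0<\theta\le1\le\Lambda$. Suppose that $\tau_0$ is joined to
$\tau_1=\sigma_F(\tau_0)$ by a path of length at most $\Lambda$. Suppose
that $\norm{d\sigma_F}\le\theta/(2\Lambda)$ on this path and on the closed
ball of radius $\theta$ about $\tau_1$. Then $\sigma_F$ has a fixed point in
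this ball.
\end{lemma}

\begin{proof}
The successive images of the path join up to form a path starting at
$\tau_1$. By induction they stay in the ball and have lengths at most
$\theta/2,\theta/4,\dots$. Hence the orbit of $\tau_0$ converges.
\end{proof}

\begin{prop}\label{prop:fixed}
Let $0<\theta\le r_0$ and $0\le L\le\log d$. Outside an event of probability
at most
\[ Ce^{CL}\,\theta^{-2}\,d^{-1/4}(\log d)^{n+3}, \]
the following holds. Suppose that $F$ is a representative and that
$\sigma_F(\tau_0)$ is within distance $r_0$ of $\sigma_h(\cS)$ for some $h$
of word length at most $L$. Then $\sigma_F$ has a fixed point $x$ with
$\dist(x,\sigma_F(\tau_0))\le\theta$ and $\norm{d\sigma_F(x)}\le\theta/2$.
\end{prop}

\begin{proof}
Let $y=Cd^{1/4}\log^3d$, with $C$ large. Truncate each sector of $\cS$ by
the conditions $\mathrm{Im}\,s_j\le y$ for $j\le k$. By
Lemma~\ref{lem:charts}, a truncated sector has heights $O(y)$ and is covered
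by $O(\log^md)$ balls of radius $r_0$ centered in it. Lowering the
$\mathrm{Im}\,s_j$ joins each of its points, within it, to a fixed compact
set by a path of length $O(\log d)$.

Let $K$ be a closed ball about $\tau_0$ which contains these compact sets
and the images of $\tau_0$ under the generators and their inverses. Let
$\cN$ be the union of the translates of $K$ and of the truncated sectors by
all elements of word length at most $L$. Then $\cN$ is covered by
$O(e^{CL}\log^md)$ balls of radius $r_0$ whose centers have height $O(y)$.
There is $\Lambda\asymp\log d$ such that every point of $\cN$ is joined to
$\tau_0$ in $\cN$ by a path of length at most $\Lambda-1$.

Apply Theorem~\ref{thm:derivative} and Markov's inequality to the concentric
balls of radius $4r_0$. We get $\norm{d\sigma_F}\le\theta/(2\Lambda)$ on the
$3r_0$-neighborhood of $\cN$, except with probability
\[ O\bigl(e^{CL}\log^md\cdot y\,\eps_d\cdot\Lambda^2\theta^{-2}\bigr). \]
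This is the stated bound. It also absorbs the exceptional probability in
Theorem~\ref{thm:height}.

Outside these two events, let $F$ be as in the statement. Choose
$\tau\in\sigma_h(\cS)$ within $r_0$ of $\sigma_F(\tau_0)$. Its height is
comparable to that of $\sigma_F(\tau_0)$. Since the constant in $y$ is
large, Lemma~\ref{lem:charts}(3) gives $\tau\in\cN$. Now apply
Lemma~\ref{lem:banach} to a path in $\cN$ from $\tau_0$ to $\tau$, followed
by a geodesic to $\sigma_F(\tau_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $F$ is reduced, then $\sigma_{F\circ h}(\tau_0)\in\sigma_h(\cS)$. Apply
Proposition~\ref{prop:fixed} with $\theta=r_0$ and $L=c\log d$, where $c$ is
small in terms of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Here $\cT=\bbH$. A Thurston map $F$ is isotopic to a $K$-quasiregular map if
and only if $\dist(\tau_0,\sigma_F(\tau_0))\le\log K$. Lifted charts are
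$1$-Lipschitz, so a reduced $F$ satisfies
\[ \dist(\tau_0,\sigma_F(\tau_0))\le\log\height(\sigma_F(\tau_0))+C. \]
Thus (1) follows from Theorem~\ref{thm:height}.

For (2), let $R=(1/2-\eta)\log d$. The density of the hyperbolic area form
pulled back by $\sigma_F$ is subharmonic. So the mean value inequality gives
\[ \sup_{B(\tau_0,R+2)}\norm{d\sigma_F}^2\lesssim\int_{B(\tau_0,R+3)}\norm{d\sigma_F}^2\,d\mu. \]
The orbit of $\tau_0$ is uniformly separated, so any ball of radius $R+3$
contains $O(e^R)$ of its points. Equivalently, every $G$-orbit meets
$B(\tau_0,R+3)$ in $O(e^R)$ points. By Theorem~\ref{thm:derivative}, the
expectation of the right side is $O(e^R\eps_d)=O(d^{-\eta}\log d)$. Hence,
except with probability $O(d^{-\eta}\log^3d)$, we have
$\norm{d\sigma_F}\le1/(2R+2)$ on $B(\tau_0,R+2)$. Apply
Lemma~\ref{lem:banach} with $\theta=1$ and $\Lambda=R+1$.
\end{proof}

\section{Typical multipliers are small}\label{sec:mult}

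Let $\gamma\subset S^2-P$ be a simple closed curve with at least two points
of $P$ on each side. A \emph{loop} of a cover $g$ is a component of
$g^{-1}(\gamma)$. For a marked cover and a four-point set $Q\subset P$,
define the \emph{multiplier}
\[ \delta_Q(\gamma)=\sum_{\gamma'}\frac1{\deg(\gamma'\to\gamma)}. \]
The sum is over the loops $\gamma'$ which have two of the four marked points
labelled by $Q$ on each side.

\begin{thm}\label{thm:mult}
For all $\gamma$ and $Q$, we have $\bbE\,\delta_Q(\gamma)\lesssim\eps_d$.
\end{thm}

The idea is to compare a loop of degree $\ell$ with a loop of degree one. We
write $U\preceq V$ if each coefficient of the power series $U$ is at most
the corresponding coefficient of $V$.

\begin{proof}
Let $\Delta_A$ and $\Delta_B$ be the closed discs bounded by $\gamma$. They
contain $a\ge2$ and $b\ge2$ points of $P$. Fix a basepoint on $\gamma$.

{\bf Cutting along a loop.} An \emph{$A$-disc of perimeter $\ell$} is a
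closed disc with a branched map to $S^2$, branched only over $P$, which maps
the boundary onto $\gamma$ as a covering of degree $\ell$ and maps a collar
of the boundary into $\Delta_A$. It is \emph{rooted} by the choice of a
boundary point over the basepoint. Let $A_\ell(z)$ be the generating
function of rooted $A$-discs of perimeter $\ell$, where $z$ counts vertices.
Define $B_\ell(z)$ likewise.

Cutting gives a bijection from covers with a rooted loop of degree $\ell$ to
pairs consisting of a rooted $A$-disc and a rooted $B$-disc of perimeter
$\ell$. Rooted objects have no automorphisms, and a cover has $d$ rooted
loops. So
\begin{equation}\label{eq:cut}
\sum_\ell\,[z^N]\,A_\ell B_\ell=d\,Z_d .
\end{equation}
Suppose that a loop has $v_A$ and $v_B$ vertices on its two sides. Then it
separates $6(v_A)_2(v_B)_2$ ordered quadruples of distinct vertices into two
pairs. A loop of degree $\ell$ has $\ell$ rootings and contributes $1/\ell$
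to the multiplier. Therefore
\begin{equation}\label{eq:mean}
\bbE\,\delta_Q(\gamma)=\frac6{(N)_4\,Z_d}\sum_{\ell=1}^d\frac1{\ell^2}\,[z^N]\,z^4A_\ell''B_\ell''.
\end{equation}

{\bf A formula for $A_\ell'$.} Put $\alpha=a-1$ and
$c_\ell=\binom{a\ell-1}{\ell}$. We use the main theorem of \cite{BMS} in the
following form. Consider the connected planar covers of $\Delta_A$, branched
only over $P$, with $r+1$ numbered and rooted boundary circles of degrees
$\ell_0,\dots,\ell_r$. Let $K=\alpha(\ell_0+\dots+\ell_r)$. Such a cover has
$K-r+1$ vertices, and the number of them is
\[ a\,\frac{(K-1)!}{(K-r+1)!}\prod_{i=0}^r\ell_ic_{\ell_i}. \]

In an $A$-disc, the component of the preimage of $\Delta_A$ which contains
the boundary is such a cover, with $\ell_0=\ell$. Each of its other boundary
circles bounds a $B$-disc. Those circles can be numbered and rooted in
$r!\,\ell_1\cdots\ell_r$ ways. Hence
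\[ A_\ell(z)=a\ell c_\ell\,W_\ell(z,q(z)),\qquad q_j(z)=c_jB_j(z), \]
where
\[ W_\ell(z,q)=\sum_{r\ge0}\frac1{r!}\sum_{\ell_1,\dots,\ell_r\ge1}
q_{\ell_1}\cdots q_{\ell_r}\frac{(K-1)!}{(K-r+1)!}\,z^{K-r+1}. \]
The substitution makes sense because $A_j$ and $B_j$ are divisible by
$z^{j+1}$. Let $R$ be the series defined by
$R=z+\sum_{j\ge1}q_jR^{\alpha j}$. Lagrange inversion gives, for $s\ge1$,
\[ \frac{R^s}s=\sum_{r\ge0}\frac1{r!}\sum_{\ell_1,\dots,\ell_r\ge1}
q_{\ell_1}\cdots q_{\ell_r}\frac{(K'-1)!}{(K'-r)!}\,z^{K'-r},
\quad K'=s+\alpha\sum_{i=1}^r\ell_i. \]
Comparing terms, we find
\[ \frac{\partial W_\ell}{\partial z}=\frac{R^{\alpha\ell}}{\alpha\ell},\qquad
\frac{\partial W_\ell}{\partial q_j}=\frac{R^{\alpha(\ell+j)}}{\alpha(\ell+j)}. \]
These identities are cases of a formula of Collet and Fusy \cite{CF}. Now
substitute $q=q(z)$, and put $q_0(z)=z$. Then $R=R(z)$ has nonnegative
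coefficients, and the chain rule gives
\begin{equation}\label{eq:first}
A_\ell'=a\ell c_\ell\sum_{j\ge0}q_j'\,\frac{R^{\alpha(\ell+j)}}{\alpha(\ell+j)}.
\end{equation}

{\bf Comparison with perimeter one.} Differentiating again,
\[ A_\ell''=a\ell c_\ell\,R^{\alpha(\ell-1)}\sum_{j\ge0}
\Bigl(q_j''\,\frac{R^{\alpha(1+j)}}{\alpha(\ell+j)}+q_j'R'R^{\alpha(1+j)-1}\Bigr). \]
The coefficients of the sum can only increase if $\ell$ is replaced by $1$.
By Stirling's formula, $c_\ell\asymp\ell^{-1/2}\beta^\ell$, where
$\beta=a^a/\alpha^\alpha$. Put $T_A=\beta R^\alpha$. We obtain
\[ A_\ell''\preceq C\,\ell^{1/2}\,T_A^{\ell-1}A_1''
\qquad\text{and}\qquad
A_\ell'\succeq c\,\ell^{-1/2}\,T_A^\ell. \]
The second inequality comes from the term $j=0$ of \eqref{eq:first}. The
same holds for $B_\ell$, with a series $T_B$. Put $T=T_AT_B$. Then
\begin{equation}\label{eq:compare}
\ell^{-2}A_\ell''B_\ell''\preceq C\,\ell^{-1}T^{\ell-1}A_1''B_1''
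\qquad\text{and}\qquad
A_\ell'B_\ell'\succeq c\,\ell^{-1}T^\ell.
\end{equation}

{\bf Extracting coefficients.} Let $0<z<z_0$. By \eqref{eq:cut} and
\eqref{eq:Z}, the sum $\sum_\ell A_\ell'(z)B_\ell'(z)$ converges. By
\eqref{eq:compare}, so does $\sum_\ell T(z)^\ell/\ell$. Hence $T(z)<1$, and
monotone convergence gives $T(z_0)\le1$.

The disc $\Delta_B$ is itself a $B$-disc of perimeter one, so
$z^b\preceq B_1$. Thus \eqref{eq:cut} and \eqref{eq:Z} give
$[z^v]A_1\lesssim z_0^{-v}v^{-5/2}$, and likewise for $B_1$. It follows that
\[ [z^v]\,z^4A_1''B_1''\lesssim z_0^{-v}\sum_{0<i<v}i^{-1/2}(v-i)^{-1/2}\lesssim z_0^{-v}. \]
Since $T$ has nonnegative coefficients,
\[ [z^N]\,T^{\ell-1}z^4A_1''B_1''\lesssim z_0^{-N}\,T(z_0)^{\ell-1}\le z_0^{-N}. \]
By \eqref{eq:compare}, the sum in \eqref{eq:mean} is therefore
$O(z_0^{-N}\log d)$. Finally, $(N)_4Z_d\asymp z_0^{-N}d^{1/2}$. This proves
Theorem~\ref{thm:mult}.
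\end{proof}

\section{How multipliers control the derivative}\label{sec:derivative}

We first turn Theorem~\ref{thm:mult} into an area bound along algebraic
curves.

\begin{lemma}\label{lem:area}
Let $V\subset\Mbar$ be a smooth projective curve, possibly disconnected.
Suppose that it meets the boundary in $e$ points, all of them transverse
intersections at smooth points of the boundary. Then for every $Q$,
\[ \frac1D\int_{Y^{-1}(V\cap\cM)}(\lambda_Q\circ X)^*\omega\lesssim e\,\eps_d. \]
\end{lemma}

\begin{proof}
The curve $\widetilde V=Y^{-1}(V\cap\cM)$ is a compact Riemann surface with
finitely many punctures. The function $\lambda=\lambda_Q\circ X$ maps it to
$\Sigma$, so it extends over the punctures by Picard's theorem. The integral
equals $2\pi\deg\lambda$.

Fix one of the $e$ boundary points. A small loop around it is the Dehn twist
$\mathsf T_\gamma$ about some curve $\gamma$. The punctures above this point
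correspond to the orbits of $\mathsf T_\gamma$ on the set of marked covers.
Consider an orbit of length $w$. The multiplier $\delta=\delta_Q(\gamma)$ is
constant on it.

Choose $u\ge1$ so that $uw$ is divisible by the degree of every loop. Then
$\mathsf T_\gamma^{uw}$ lifts to the product over all loops $\gamma'$ of
$\mathsf T_{\gamma'}^{uw/\deg\gamma'}$. Forget all marked points other than
the four labelled by $Q$. The loops counted by $\delta$ become parallel, and
the twists about the other loops become trivial. So $\lambda$ sends the
$u$-th power of a small loop about the puncture to the $(uw\delta)$-th power
of a simple peripheral loop of $\Sigma$. If $\delta=0$, then $\lambda$ maps
the puncture into $\Sigma$. Otherwise it maps the puncture to $0$, $1$ or
$\infty$ with local degree $w\delta$.

Summing over the orbits gives $D\,\bbE\,\delta_Q(\gamma)$. Summing next over
the $e$ boundary points gives the number of preimages of $\{0,1,\infty\}$
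with multiplicity, which is $3\deg\lambda$. Now apply
Theorem~\ref{thm:mult}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:derivative}]
Fix a lifted chart $\Phi$, an index $j$ and a set $Q$. The coordinates $t_i$
with $i\ne j$ extend to a morphism $\Mbar\to(\bbP^1)^{m-1}$. By generic
smoothness and a dimension count, its generic fiber satisfies the hypothesis
of Lemma~\ref{lem:area}, with $e$ bounded. So almost every coordinate disc
of the chart in the direction $j$ is an open subset of such a curve.

Put $\phi=\lambda_Q\circ\sigma_F\circ\Phi\colon\Omega\to\Sigma$. This map
depends only on the marked cover. Let $E$ be a subset of the $j$-th factor of
$\Omega$ on which $t_j$ is at most $M$-to-one. For almost every value of the
other variables, Lemma~\ref{lem:area} gives
\begin{equation}\label{eq:slice}
\bbE\int_E\phi^*\omega\lesssim M\eps_d .
\end{equation}
Let $|\partial_j\phi|$ be the norm of the $j$-th partial derivative, for the
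hyperbolic metrics. By Lemma~\ref{lem:charts}(1), on the regions considered
there,
\begin{equation}\label{eq:partials}
\norm{d\sigma_F}^2\circ\Phi\lesssim\sum_{Q,j}|\partial_j\phi|^2 .
\end{equation}

Let $\tau=\Phi(s)$ with $\max|t_i|\le1/2$. Identify each factor of $\Omega$
with $\bbD$ so that $s$ becomes the origin, and let $\zeta_i$ be the new
coordinates. Then $\Pi(s,r_1)$ and $\Pi(s,2r_1)$ are fixed round polydiscs.
Let $\rho$ be the hyperbolic density of $\Sigma$. On $\Pi(s,2r_1)$, the
function $|\partial_j\phi|^2$ is comparable to
\[ \psi=\rho(\phi)^2\,|\partial\phi/\partial\zeta_j|^2. \]
Since $\log\rho$ is subharmonic, $\psi$ is plurisubharmonic. So its supremum
on $\Pi(s,r_1)$ is at most a constant times its integral over
$\Pi(s,2r_1)$.

Integrate first in $\zeta_j$. The result is $\int_E\phi^*\omega$, where $E$
is the hyperbolic disc of radius $2r_1$ about $s_j$. If $j>k$, then $t_j$ is
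injective on $E$. If $j\le k$, then $E$ has Euclidean width
$O(\mathrm{Im}\,s_j)$, so $t_j$ is at most $O(\height(\tau))$-to-one on $E$.
Thus \eqref{eq:slice} gives
\[ \bbE\sup_{\Pi(s,r_1)}|\partial_j\phi|^2\lesssim\height(\tau)\,\eps_d. \]
The first assertion now follows from \eqref{eq:partials} and
Lemma~\ref{lem:charts}(2).

For the second assertion, integrate \eqref{eq:partials} over the region which
defines a sector. In the term with index $j$, integrate first in $s_j$ and
use \eqref{eq:slice} with $M=3$. The remaining factors of the region have
finite hyperbolic area. Finitely many sectors cover $\cM$, so we are done.
\end{proof}

\section{Typical covers have small height}\label{sec:height}

We prove Theorem~\ref{thm:height} in this section. Write
$P=\{p_1,\dots,p_n\}$. Let $\Gamma_0$ be the graph formed by a Jordan curve
through $p_1,\dots,p_{n-1}$ which avoids $p_n$, and an arc from $p_n$ to
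$p_1$ which is otherwise disjoint from that curve. For a cover $g$, let
$\diam(g)$ be the diameter of the graph $g^{-1}(\Gamma_0)$. The theorem
follows at once from the next two propositions.

\begin{prop}
If $g$ is the cover underlying $F$, then
$\height(\sigma_F(\tau_0))\lesssim\diam(g)\log d$.
\end{prop}

\begin{proof}
Uniformize the source, so that $g$ is rational. Then $\sigma_F(\tau_0)$ is
represented by $n$ vertices of $g$, and it suffices to bound the
cross-ratios of vertices.

For each $i$, fix a Jordan domain $U_i$ which contains the closed half-edges
of $\Gamma_0$ at $p_i$ and no other point of $P$. Fix a Riemann map
$\psi_i\colon(\bbD,0)\to(U_i,p_i)$. Let $v$ be a vertex over $p_i$, of local
degree $e\le d$. The component $U_v$ of $g^{-1}(U_i)$ containing $v$ contains
no other vertex. It has a Riemann map $\varphi_v$ with
$g(\varphi_v(z))=\psi_i(z^e)$. For distinct vertices put
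\[ r_v=|\varphi_v'(0)|,\qquad \chi(v,w)=\frac{|v-w|^2}{r_vr_w}. \]
The quantity $\chi$ is M\"obius invariant. We need three facts about it.

First, $\chi(v,w)\ge1/16$. To see this, move a third vertex to $\infty$ and
apply Koebe's one-quarter theorem to $\varphi_v$ and $\varphi_w$.

Second, $\chi(u,v)\le16\,\chi(u,w)\chi(v,w)$. To see this, normalize so that
$w=\infty$ and $\varphi_w(z)=1/z+O(1)$. Then $\chi(u,w)=1/r_u$ and
$\chi(v,w)=1/r_v$. The complement of $U_w$ has diameter at most $4$ and
contains $u$ and $v$.

Third, $\chi(v,w)\le d^C$ if $v$ and $w$ are adjacent. Again move a third
vertex to $\infty$. The midpoint of an edge from $v$ to $w$ is
$\zeta=\varphi_v(z)=\varphi_w(z')$, where $|z|,|z'|\le1-c/d$. Differentiate
the equation defining $\varphi_v$, using the spherical metric in the target.
Since $z^e$ is one of finitely many fixed nonzero points, we get
\[ c\le|\varphi_v'(z)|\,|g'(\zeta)|\le Cd, \]
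and likewise for $w$. Koebe's distortion and growth theorems give
\[ c/d\le|\varphi_v'(z)|/r_v\le Cd^3,\qquad |\zeta-v|\le Cd^2r_v, \]
and likewise for $w$. Hence $r_v/r_w$ and $r_w/r_v$ are $O(d^5)$, and
$|v-w|\lesssim d^2(r_v+r_w)$. The third fact follows.

Applying the second and third facts along a shortest path, and then the
first, we find $|\log\chi(v,w)|\lesssim\diam(g)\log d$ for all $v\ne w$.
Finally,
\[ \left|\frac{(v_1-v_2)(v_3-v_4)}{(v_1-v_3)(v_2-v_4)}\right|^2
=\frac{\chi(v_1,v_2)\chi(v_3,v_4)}{\chi(v_1,v_3)\chi(v_2,v_4)}.\qedhere \]
\end{proof}

\begin{prop}
With probability $1-O(1/d)$, we have $\diam(g)\lesssim d^{1/4}\log^2d$.
\end{prop}

\begin{proof}
Put $p=n-1$. The preimage of the Jordan curve is a planar
\emph{$p$-constellation}. It has $d$ dark faces of degree $p$, and light
faces whose degrees are multiples of $p$, one around each vertex over $p_n$.
Conversely, a constellation has $p$ cyclic colorings of its vertices, and
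each coloring determines a cover. It suffices to bound the diameter of the
constellation.

We use a bijection of Bouttier, Fusy and Guitter \cite[Proposition 3]{BFG}.
It matches constellations having $d$ dark faces and a distinguished vertex
$o$ with \emph{descending mobiles} having $d$ black vertices. Such a mobile
is a bicolored plane tree whose black vertices have degree $p$. Its white
vertices carry integer labels, of minimum $1$, which read
$i+p-1,\dots,i+1,i$ around each black vertex, for some $i$. Each vertex
$v\ne o$ of the constellation corresponds to a white vertex. Its label is
the length of a shortest directed path from $o$ to $v$, where edges are
directed around the dark faces. So the diameter is at most twice the largest
label.

Root the mobile at one of its $pd$ white corners, and shift the labels so
that the root has label $0$. A uniform rooted mobile corresponds to our
random cover biased by the number of choices of $o$. That number lies between
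$1$ and $N$. So it suffices to show that, in a uniform rooted mobile, all
labels are $O(d^{1/4}\log^2d)$ except with probability $O(d^{-2})$.

Removing the first black neighbor of the root splits a rooted mobile into
$p$ rooted mobiles. The only further datum is the rank of the root label
among the $p$ labels around that black vertex. Thus a uniform rooted mobile
is encoded by a uniform $p$-ary plane tree with $d$ internal nodes, together
with an independent uniform element of $\mathbb Z/p$ at each internal node.
The white vertices correspond to the leaves. Given the tree, the label of a
leaf is a sum of independent increments, one for each ancestor. Each
increment is a difference of two uniformly distributed ranks, so it has mean
zero and absolute value less than $p$.

The tree is a critical Galton--Watson tree with finite variance, conditioned
on its size. By \cite{ADJ}, its height exceeds $H$ with probability
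$O(e^{-cH^2/d})$. Take $H=d^{1/2}\log d$. If the height is at most $H$, then
by Hoeffding's inequality a given label exceeds $d^{1/4}\log^2d$ in absolute
value with probability at most $2e^{-c\log^3d}$. A union bound over the
leaves completes the proof.
\end{proof}

\section{Counting rational maps}\label{sec:count}

This section proves Theorem~\ref{thm:count}. Consider pairs $(F,x)$, where
$F$ is an isotopy class of Thurston maps of degree $d$ and $\sigma_F(x)=x$.
The group $G$ acts freely on these pairs by conjugation. The orbits
correspond to the solutions of $X=Y$ in $\cW$. They also correspond to the
conjugacy classes of rational maps equipped with a forward invariant set,
labelled by $P$, which contains the critical values \cite{Ko,R2}. By
Thurston's rigidity theorem \cite{DH}, the elements of $\cR_n(d)$ are
isolated solutions.

{\bf The upper bound.} Normalize three points of $P$ to be $0,1,\infty$. Then
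$X=(X_1,\dots,X_m)$ and $Y=(Y_1,\dots,Y_m)$, where each coordinate is a
cross-ratio. Choose a smooth projective compactification of $\cW$ on which
all of these are morphisms to $\bbP^1$. The equation $X_i=Y_i$ is the
vanishing of a section of the globally generated line bundle
$X_i^*\mathcal O(1)\otimes Y_i^*\mathcal O(1)$. Isolated common zeros persist
when the sections are perturbed to generic ones. So their number is at most
the intersection number of these $m$ bundles. That number is $\sum_Id_I$,
where $I$ runs over the subsets of $\{1,\dots,m\}$ and
\[ d_I=(2\pi)^{-m}\int_{\cW}\ \bigwedge_{i\in I}X_i^*\omega\wedge\bigwedge_{i\notin I}Y_i^*\omega \]
is the degree of the corresponding map to $(\bbP^1)^m$.

We have $d_\emptyset=D$. On each sheet of $Y$, we have $Y_i^*\omega\le\varpi$
and $X_i^*\omega\le\norm{d\sigma_F}^2\varpi$. Recall that
$\norm{d\sigma_F}\lesssim1$. So for $I\ne\emptyset$,
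Theorem~\ref{thm:derivative} gives
\[ d_I\lesssim D\int_{\cM}\bbE\norm{d\sigma_F}^2\,d\mu\lesssim D\eps_d. \]
Therefore
\begin{equation}\label{eq:upper}
\#\cR_n(d)\le(1+C\eps_d)\,D.
\end{equation}

{\bf The lower bound.} Let $\theta=d^{-1/12}$, and take $d$ so large that
$\theta\le r_0/4$. Call a marked cover \emph{good} if the conclusion of
Proposition~\ref{prop:fixed} holds for it with this $\theta$ and with $L=0$,
and if every point of $P$ is a critical value. The last condition fails with
exponentially small probability, by \eqref{eq:Z} and the inequality
$\kappa_{n-1}<\kappa_n$. So the number of good marked covers is at least
$(1-Cd^{-1/13})D$.

Let $\cE$ consist of the pairs $(F,x)$ which Proposition~\ref{prop:fixed}
produces from good marked covers, together with their conjugates. Let $\nu$
be the number of $G$-orbits in $\cE$. Each of these maps has postcritical set
$P$, and $\norm{d\sigma_F(x)}\le\theta/2$. In particular none is a flexible
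Latt\`es map, whose pullback map is the identity. So the orbits give $\nu$
distinct elements of $\cR_n(d)$, all satisfying the eigenvalue bound.

Different marked covers could yield conjugate maps. We control this by a
volume count. Choose a measurable set $\cF\subset\cS$ which meets each
$G$-orbit in $\cT$ exactly once. For any $r\in[r_0/2,r_0]$, unfolding the
action of $G$ gives
\begin{equation}\label{eq:unfold}
\nu=\sum_{(F,x)\in\cE}\frac{\mu(\cF\cap B(x,r))}{\mu(B(x,r))}.
\end{equation}

Fix a good marked cover $\xi$. As $F$ runs over its representatives, the
point $x'=\sigma_F(\tau_0)$ runs over a $G$-orbit. So
$V_\xi(r)=\mu(B(x',r))$ does not depend on $F$. Suppose that
$B(x',r-\theta)$ meets $\cF$. Then Proposition~\ref{prop:fixed} gives a pair
$(F,x)\in\cE$ with $\dist(x,x')\le\theta$. Its term in \eqref{eq:unfold} is
at least
\[ \mu(\cF\cap B(x',r-\theta))\big/V_\xi(r+\theta). \]
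As $x'$ runs over its orbit, the numerators add up to $V_\xi(r-\theta)$.
Distinct choices of $(\xi,x')$ give distinct classes $F$. Hence
\[ \nu\ge\sum_{\xi\text{ good}}\frac{V_\xi(r-\theta)}{V_\xi(r+\theta)}
\ge\sum_{\xi\text{ good}}\Bigl(1-\log\frac{V_\xi(r+\theta)}{V_\xi(r-\theta)}\Bigr). \]
Now average over $r$. Since $V_\xi$ is increasing, the integral telescopes,
and Lemma~\ref{lem:charts} gives
\[ \int_{r_0/2}^{r_0}\log\frac{V_\xi(r+\theta)}{V_\xi(r-\theta)}\,dr
\le2\theta\log\frac{V_\xi(2r_0)}{V_\xi(r_0/4)}\lesssim\theta. \]
Therefore $\nu\ge(1-Cd^{-1/13})D$. Together with \eqref{eq:upper}, this gives
the asymptotic formula. It also shows that $\cE$ accounts for all but a
fraction $O(d^{-1/13})$ of $\cR_n(d)$. This proves Theorem~\ref{thm:count}
and the first remark following it. \qed

\end{document}
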